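\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{Rational maps of hyperbolic dimension\\ at most one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Shishikura \cite{Sh} defined the {\em hyperbolic dimension} $h(f)$ of a
rational map $f$ as the supremum of the Hausdorff dimensions of compact
forward invariant sets on which some iterate of $f$ is expanding.
This number is the first zero of the geometric pressure
\cite[Chapter 12]{PU}, and it is a lower bound for the Hausdorff dimension
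of the Julia set $J(f)$. It is an old problem to decide when the two are
equal, that is, when Bowen's formula holds; see the introduction of
\cite{R}. Equality has been proved under various restrictions on the
critical orbits \cite{U,McM,GS,RS}. In general it fails: Avila and Lyubich
\cite{AL1,AL2} found quadratic polynomials with $h(f)<2=\dim_H J(f)$.

We show that in low dimension no restriction is needed:

\begin{thm}\label{main}
Let $f\colon\bar\C\to\bar\C$ be a rational map of degree at least two, and
suppose that $h=h(f)\le 1$. Then there is a constant $C$ such that, for every
$r\in(0,1)$, the set $J(f)$ can be covered by at most $Cr^{-h}$ spherical
discs of radius $r$.

Consequently the Hausdorff, packing and box dimensions of $J(f)$ are all
equal to $h$, and the $h$-dimensional Hausdorff measure of $J(f)$ is finite.
\end{thm}

\begin{cor}
Let $t\le 1$. A rational map satisfies $\dim_HJ(f)\le t$ if and only if
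$h(f)\le t$. The maps of a given degree with $\dim_HJ(f)\le t$ form a
closed set.
\end{cor}

The second statement follows from the first because $h(f)$ is lower
semicontinuous \cite{Sh}.

Thus every Julia set of dimension greater than one contains an expanding set
of dimension greater than one. Rempe-Gillen \cite{R} asks whether
$h(f)<\dim_HJ(f)<2$ is possible for a rational map. Theorem~\ref{main}
shows that it is impossible when $h(f)\le1$. We do not address the range
$h(f)>1$, and we do not know whether the bound $1$ in Theorem~\ref{main}
can be raised.

The proof gives more information about the maps in question.

\begin{thm}\label{second}
Let $f$ be a rational map of degree at least two. Suppose that either $h<1$,
or $h=1$ and $J(f)$ is not contained in a circle. Then:

\noindent
(i) The Fatou set is the basin of a single fixed point $a$. This point is
either attracting, or parabolic with multiplier $1$ and one petal.

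\noindent
(ii) Let $w\ne a$ be a point of the Fatou set which is not on the forward
orbit of a critical point. Let $\nu(R)$ be the number of pairs $(n,y)$ with
$f^n(y)=w$ and $|Df^n(y)|\le R$. There is a constant $C$ such that, for every
$\epsilon>0$ and all sufficiently large $R$,
$$R^{h-\epsilon}\le \nu(R)\le CR^h.$$
In particular, the Poincar\'e series of $f$ at $w$ has critical exponent $h$.

\noindent
(iii) If $m$ is an $h$-conformal probability measure on $J(f)$ and
$\epsilon>0$, then there is $c>0$ such that
$m(B(z,r))\ge c\,r^{h+\epsilon}$ for all $z\in J(f)$ and $r\in(0,1)$.
\end{thm}

\noindent
{\em Remarks.}
The closest earlier results are those of Graczyk and Smirnov \cite{GS} and of
Rivera-Letelier and Shen \cite{RS}, who identify the same dimensions assuming
growth of the derivative along critical orbits or backward contraction,
and of Avila and Lyubich \cite{AL1}, who identify the Hausdorff and hyperbolic
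dimensions for Feigenbaum maps with a priori bounds whose Julia sets have
zero area. In Theorem~\ref{main} the postcritical set is arbitrary, and zero
area is a conclusion. For Kleinian groups, the relation between the critical
exponent and the dimension of the limit set is due to Bishop and Jones
\cite{BJ}.

Another line of work shows that $\dim_HJ(f)>1$, apart from circles and arcs,
for polynomials whose Julia sets are not totally disconnected \cite{PZ} and
for rational maps with connected Julia sets \cite{GX}. These results do not
determine the dimension of a Cantor Julia set, which can be anything up
to $2$ \cite{Y}.

In the case $h=1$ we use a theorem of Eremenko and van Strien \cite{EvS}. They
prove that {\em if all repelling cycles of a rational map have real
multipliers, then the map is a Latt\`es map or its Julia set lies in a circle}.
In the last step of their proof, the fact that a dimension does not exceed
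one is used to recover a Poincar\'e function from its zeros and poles.
Our argument resembles this step in using $h\le1$ to control the iterates by their partial
fraction expansions. This produces a distance and a conformal metric which
$f$ does not expand. When $h=1$, the distance can fail to be strictly
contracted only if all repelling multipliers are real, and the theorem of
Eremenko and van Strien is what settles this case.

Three other sources should be named. Our distance and metric are relatives of
the metric which Nayatani \cite{N} attached to a Patterson--Sullivan measure.
The inequality for traces in Lemma~\ref{trace} is an analog of Thurston's
inequality for quadratic differentials \cite{DH}. The final passage from the
Fatou set to the box dimension is that of Bishop \cite{B}.

Section 1 contains the proof of Theorem~\ref{main}. Theorem~\ref{second}
and some examples are the subject of Section 2.

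\section{Proof of Theorem 1}

We write $J$ and $F$ for the Julia and Fatou sets, and $d$ for the degree
of $f$. Distances and discs $B(z,r)$ refer to the chordal distance
$$[z,w]=\frac{|z-w|}{\sqrt{1+|z|^2}\sqrt{1+|w|^2}}\le 1 .$$
Areas, and absolute values of derivatives and of $1$-forms, refer to the
metric $|dz|/(1+|z|^2)$. The letters $c$ and $C$ denote positive constants
which may change from line to line.

If $h=1$ and $J$ lies in a circle, Theorem~\ref{main} is obvious. So from now
on we assume that
\begin{equation}\label{hyp}
\mbox{either $h<1$, or $h=1$ and $J$ is not contained in a circle.}
\end{equation}

A probability measure $m$ on $J$ is {\em $t$-conformal} if
$m(f(A))=\int_A|Df|^t\,dm$ for each Borel set $A\subset J$ on which $f$ is
injective. By a theorem of Denker, Urba\'nski and Przytycki
\cite{DU1,P}, \cite[Chapter 12]{PU}, the number $h$ is positive and is the
least $t$ for which such a measure exists. We fix an $h$-conformal
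measure $m$. It is also $h$-conformal for the iterates of $f$. It gives no
mass to critical values, and for every Borel function $u\ge0$,
\begin{equation}\label{conf}
\int\sum_{f(y)=x}\frac{u(y)}{|Df(y)|^h}\,dm(x)\le\int u\,dm .
\end{equation}
If an open set $O$ meets $J$, then $f^n(O)\supset J$ for some $n$.
Applying (\ref{conf}) to $f^n$ and the indicator function of $O$, we see
that $m(O)>0$.

Let $\alpha$ be a meromorphic $1$-form on $\bar\C$. Its {\em trace}
$f_*\alpha$ is the sum of its pullbacks by the $d$ local branches of $f^{-1}$.
This is again a meromorphic $1$-form, and
$$\Res_x(\phi\, f_*\alpha)=\sum_{f(y)=x}\Res_y\big((\phi\circ f)\,\alpha\big)$$
for every $\phi$ holomorphic near $x$. Taking for $\phi$ the powers of a local
coordinate, we find that the poles of $f_*\alpha$ are images of poles of
$\alpha$. In particular, critical values do not create new poles.
Put
$$\|\alpha\|=\int|\alpha|^h\,dm\in[0,\infty].$$

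\begin{lemma}\label{trace}
$\|f_*\alpha\|\le\|\alpha\|$.
\end{lemma}

\begin{proof}
Since $h\le1$, at every point $x$ which is not a critical value we have
\begin{equation}\label{point}
|f_*\alpha(x)|^h\le\sum_{f(y)=x}\frac{|\alpha(y)|^h}{|Df(y)|^h}.
\end{equation}
Integrate and use (\ref{conf}).
\end{proof}

We apply this first to forms with two simple poles, and then to forms with
one pole of high order.

\subsection{Forms with two simple poles}

For $w\ne w'$, let $\omega_{w,w'}$ be the form whose only poles are simple
poles at $w$ and $w'$, with residues $1$ and $-1$. Put $\omega_{w,w}=0$.
For finite $w\neq w'$,
$$\omega_{w,w'}=\frac{(w-w')\,dy}{(y-w)(y-w')},\qquad
|\omega_{w,w'}(y)|=\frac{[w,w']}{[y,w]\,[y,w']},$$
and by rotation the second formula holds for all $w\ne w'$.
Comparison of principal parts gives
$$f_*\omega_{w,w'}=\omega_{f(w),f(w')}.$$
This identity is just the partial fraction expansion of $1/(f-x)$.
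By Lemma~\ref{trace}, $f$ does not increase the (possibly infinite) distance
$$\Phi(w,w')=\|\omega_{w,w'}\| .$$
The next two lemmas show that $f^2$ decreases it by a definite amount.

\begin{lemma}\label{circle}
If a nonconstant rational function $Q$ maps $J$ into $\R\cup\{\infty\}$, then
$J$ is contained in a circle.
\end{lemma}

\begin{proof}
Near a point of $J$ which is not critical for $Q$, the set $J$ lies in a
regular analytic arc. We recall Fatou's argument that this makes the
multipliers real. Let $p$ be a repelling periodic point with multiplier
$\lambda$. The iterated preimages of $p$ are dense in $J$, so there is a point
$q$ with $f^n(q)=p$, and a local coordinate $t$ centered at $q$ in which $J$
is real. In a local coordinate centered at $p$ we have
$f^n(t)=bt^e+O(t^{e+1})$ with $b\ne0$. The map $f^n$ is open and $J$ is
completely invariant, so every direction along which $J$ accumulates at $p$
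is $\pm b/|b|$. The set of these directions is nonempty, because $J$ is
perfect, and it is invariant under multiplication by $\lambda/|\lambda|$.
Hence $\lambda$ is real.

As $J\ne\bar\C$, the map $f$ is not a Latt\`es map. The theorem of Eremenko
and van Strien \cite[Theorem 1]{EvS} now shows that $J$ lies in a circle.
\end{proof}

\begin{lemma}\label{strict}
Let $g=f^2$. There is $\kappa>0$ such that for all $w,w'\in\bar\C$,
$$\Phi(g(w),g(w'))+\kappa\,[w,w']^h\le\Phi(w,w').$$
\end{lemma}

\begin{proof}
By compactness it suffices to prove this for $(w,w')$ in a neighborhood of a
given pair $(w_0,w_0')$, where $w_0=w_0'$ is allowed. After a rotation, $w_0$
and $w_0'$ are finite. Put
$$\alpha_{w,w'}=\frac{dy}{(y-w)(y-w')},$$
so that $\omega_{w,w'}=(w-w')\alpha_{w,w'}$. The form $\alpha_{w,w'}$ is
defined also for $w=w'$, and it has no zeros on $\bar\C$.

Call $x$ admissible for $(w,w')$ if it is not a critical value of $g$ and is
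different from $g(w)$ and $g(w')$. For such $x$, let $a_1,\dots,a_{d^2}$ be the
values at $x$ of the pullbacks of $\alpha_{w,w'}$ by the branches of $g^{-1}$.
They are nonzero cotangent vectors at $x$. The function
$$\Delta(w,w',x)=\sum_i|a_i|^h-\Big|\sum_ia_i\Big|^h$$
is nonnegative and continuous. We claim that $\Delta(w_0,w_0',x_0)>0$ for some
admissible $x_0\in J$.

If $h<1$, this holds for every admissible $x_0$. Let $h=1$, and suppose that the
claim is false. Then at each admissible $x\in J$ the $a_i$ are positive
multiples of one another. Write $\alpha=\alpha_{w_0,w_0'}$ and consider the
rational function
$$Q=\frac{g^*(g_*\alpha)}{\alpha}.$$
Its value at the $i$-th preimage of $x$ is $(\sum_ja_j)/a_i$. So $Q$ is real
and greater than $1$ on $J$ outside a finite set, and by continuity
$Q(J)\subset\R\cup\{\infty\}$.

The map $g$ has at least three critical values. Otherwise, by the
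Riemann--Hurwitz formula, it would have exactly two critical points. As
$\Crit(g)=\Crit(f)\cup f^{-1}(\Crit(f))$, the set $\Crit(f)$ would then be a
backward invariant pair of points. So $f$ would be conjugate to $z^{\pm d}$,
contrary to (\ref{hyp}).

Choose a critical point $y_0$ of $g$ with $g(y_0)\notin\{g(w_0),g(w_0')\}$.
The form $g_*\alpha$ is holomorphic at $g(y_0)$, so $Q(y_0)=0$. Thus $Q$ is not
constant, and Lemma~\ref{circle} contradicts (\ref{hyp}). This proves the claim.

By continuity, $\Delta\ge\kappa_0>0$ for $(w,w')$ near $(w_0,w_0')$ and $x$ in
a disc $O$ about $x_0$. So for these $(w,w')$, the inequality (\ref{point}) for
$g$ and $\omega_{w,w'}$ remains true when $\kappa_0|w-w'|^h$ is added to its
left side on $O$. Integrating, and using $|w-w'|\ge[w,w']$, we obtain the
lemma near $(w_0,w_0')$ with $\kappa=\kappa_0\,m(O)>0$.
\end{proof}

We deduce an analog of the Denjoy--Wolff theorem.

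\begin{lemma}\label{DW}
There is a fixed point $a$, which is attracting or has multiplier $1$, such that
$f^n(w)\to a$ for every $w\in F$. Moreover, $\area(J)=0$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the set where the potential $P(w)=\int[y,w]^{-h}dm(y)$ is
finite. It contains $F$. It has full area, because $P$ is integrable by
Fubini's theorem. The triangle inequality gives
$|\omega_{w,w'}(y)|\le[y,w]^{-1}+[y,w']^{-1}$, so
$\Phi(w,w')\le P(w)+P(w')$. Iterating Lemma~\ref{strict}, we get
\begin{equation}\label{sumh}
\sum_{n\ge0}[f^{2n}(w),f^{2n}(w')]^h<\infty,\qquad w,w'\in\Omega .
\end{equation}
Since $h\le1$ and $f$ is Lipschitz, it follows that
\begin{equation}\label{sum}
\sum_{n\ge0}[f^{n}(w),f^{n}(w')]<\infty,\qquad w,w'\in\Omega .
\end{equation}

Almost every point $w_0$ is not preperiodic and satisfies $w_0\in\Omega$ and
$f(w_0)\in\Omega$. Fix such a point and put $w_n=f^n(w_0)$. By (\ref{sum}),
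$\sum[w_n,w_{n+1}]<\infty$. So $w_n$ converges to a fixed point $a$, and
$w_n\ne a$ for all $n$.

Let $\lambda$ be the multiplier of $a$, and suppose that $|\lambda|\ge1$ and
$\lambda\ne1$. In a local coordinate centered at $a$ we have
$|f(z)-z|\ge c|z|$ near $0$, and therefore $\sum|w_n|<\infty$. We also have
$|w_{n+1}|\ge|w_n|(1-C|w_n|)$ for large $n$. The product of the factors
$1-C|w_n|$ converges, so $|w_n|$ is bounded away from zero, which is absurd.
Hence $|\lambda|<1$ or $\lambda=1$.

By (\ref{sum}), the orbit of every point of $\Omega$ converges to $a$. An orbit
which converges to an attracting or parabolic fixed point either lies in $F$
or lands on that point \cite[\S\S 8, 10]{M}. So $J\cap\Omega$ is countable,
and $J$ has zero area.
\end{proof}

\subsection{Forms with one pole of high order}

Fix an integer $k$ with $kh>2$. For $w\in F$, let $\mathcal A(w)$ be the set of
forms $\alpha$ whose only pole is $w$, and which satisfy
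$[y,w]^k|\alpha(y)|\to1$ as $y\to w$. Such a form has $k-2$ zeros
$y_1,\dots,y_{k-2}$, which can be prescribed arbitrarily in
$\bar\C\setminus\{w\}$, and
\begin{equation}\label{formula}
|\alpha(y)|=\frac1{[y,w]^k}\prod_{i=1}^{k-2}\frac{[y,y_i]}{[w,y_i]}.
\end{equation}
To check this, rotate $w$ to $0$. Then $\alpha$ is
$y^{-k}\prod(1-y/y_i)\,dy$ times a constant of modulus one. Define
$$T(w)=\inf\{\|\alpha\|:\alpha\in\mathcal A(w)\},\qquad
\tau(w)=T(w)^{1/((k-1)h)}.$$
Placing all zeros at the antipode of $w$, we obtain
\begin{equation}\label{upper}
T(w)\le\int\frac{dm(y)}{[y,w]^{kh}} .
\end{equation}

The map $f$ does not expand the conformal metric with density $\tau$:

\begin{lemma}\label{SP}
$\tau(f(w))\,|Df(w)|\le\tau(w)$ for all $w\in F$.
\end{lemma}

\begin{proof}
We may assume that $Df(w)\ne0$. If $\alpha\in\mathcal A(w)$, then the only pole
of $f_*\alpha$ is $f(w)$. Its principal part comes from the branch of $f^{-1}$
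which takes $f(w)$ to $w$. Hence
$[x,f(w)]^k|f_*\alpha(x)|\to|Df(w)|^{k-1}$ as $x\to f(w)$, that is,
$|Df(w)|^{1-k}f_*\alpha\in\mathcal A(f(w))$. Lemma~\ref{trace} gives
$|Df(w)|^{(k-1)h}\,T(f(w))\le\|\alpha\|$. Take the infimum over $\alpha$.
\end{proof}

Let $a$ be the fixed point from Lemma~\ref{DW}. Put $\rho(w)=1$ if $a$ is
attracting, and $\rho(w)=[w,a]$ if $a$ is parabolic.

\begin{lemma}\label{base}
$\tau(w)\ge c/\rho(w)$ for all $w\in F$.
\end{lemma}

\begin{proof}
Let $\alpha\in\mathcal A(w)$ have zeros $y_i$. Suppose that we have found
$s>0$ and a Borel set $E$ such that
\begin{equation}\label{E}
m(E)\ge cs^h,\qquad [y,w]\le Cs\ \mbox{ and }\ [y,y_i]\ge cs
\quad\mbox{for all $y\in E$ and all $i$.}
\end{equation}
Since $[w,y_i]\le[y,y_i]+[y,w]$, each factor of the product in (\ref{formula})
is bounded below on $E$. So $\|\alpha\|\ge cs^{h-kh}$. It is therefore enough
to find $E$ with $s$ comparable to $\rho(w)$, and with constants which do not
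depend on $w$ and $\alpha$.

Fix $k-1$ disjoint discs of radius $2\epsilon$ centered at points of $J$. One of
them contains no $y_i$, and the concentric disc of radius $\epsilon$ satisfies
(\ref{E}) with $s=1$. This proves the lemma when $a$ is attracting, and also
when $a$ is parabolic and $w$ is outside a fixed neighborhood of $a$.

Now let $a$ be parabolic with $p$ attracting petals. We claim that for small $s$,
\begin{equation}\label{annulus}
m\{y:s\le[y,a]\le2s\}\ge cs^h .
\end{equation}
Let $\psi$ be the branch of $f^{-1}$ which fixes $a$. Points of
$J\setminus\{a\}$ near $a$ lie in repelling petals. Take a small closed disc $D$
in such a petal, centered at a point of $J$. The standard description of $\psi$
in a Fatou coordinate \cite[\S 10]{M} shows that the sets $\psi^j(D)$ are
pairwise disjoint, and that uniformly for $x\in D$,
$$[\psi^j(x),a]=(b+o(1))\,j^{-1/p},\qquad |D\psi^j(x)|\ge c\,j^{-1-1/p},$$
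with a constant $b>0$. By conformality,
$m(\psi^j(D))\ge c\,j^{-(1+1/p)h}$. The annulus in (\ref{annulus}) contains at
least $cs^{-p}$ of these sets, with $j\le Cs^{-p}$. So its measure is at least
$cs^{-p+(p+1)h}=cs^hs^{p(h-1)}\ge cs^h$, as claimed.

Let $s=[w,a]$ be small. The $k-1$ annuli
$$8^ls/2<[y,a]<4\cdot8^ls,\qquad l=0,\dots,k-2,$$
are disjoint, so one of them contains no $y_i$. For this $l$, the set
$E=\{y:8^ls\le[y,a]\le2\cdot8^ls\}$ satisfies (\ref{E}), by (\ref{annulus}).
\end{proof}

Let $\delta(w)$ denote the distance from $w$ to $J$. We need Koebe's theorem in
the following form. If $\phi$ is univalent in $B(u,r)$, $r\le1/2$, and omits
$J$, then
\begin{equation}\label{koebe}
\phi(B(u,r))\supset B\big(\phi(u),\,c\,r\,|D\phi(u)|\big),
\end{equation}
where $c$ depends only on $J$. Indeed, let $z_1\in J$ be nearest to $\phi(u)$,
and take $z_2\in J$ with $[z_1,z_2]\ge\frac12\diam J$. After rotating $z_2$ to
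$\infty$, both $\phi(u)$ and $z_1$ lie in a fixed bounded part of the plane.
The Euclidean one-quarter theorem then shows that $r|D\phi(u)|$ is bounded,
and gives (\ref{koebe}).

\begin{lemma}\label{lower}
$\tau(w)\ge c/\delta(w)$ for all $w\in F$.
\end{lemma}

\begin{proof}
Put $q=\delta/\rho$, so that $0<q\le1$ on $F$. There is $\eta>0$ such that
$q\ge\eta$ eventually along every orbit in $F$. This is clear if $a$ is
attracting. If $a$ is parabolic, it holds because the orbits converge to $a$
tangentially to attracting directions, and $F$ contains a small sector about each
of these directions. We decrease $\eta$ so that $q\ge\eta$ at all critical points
in $F$ and on their entire forward orbits.

Let $w_n=f^n(w)$, and let $N\ge0$ be the first index with $q(w_N)\ge\eta/3$.
By Lemma~\ref{base},
\begin{equation}\label{one}
\tau(w_N)\ge c/\delta(w_N).
\end{equation}
If $N=0$, we are done. Otherwise put $u=w_{N-1}$ and $r=\delta(u)$. The disc
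$B(u,r/2)$ lies in $F$, and on it $\delta\le3r/2$ and $\rho\ge\rho(u)/2$.
So $q\le3q(u)<\eta$ there, and this disc contains no critical point and no point
of a forward critical orbit. Hence it carries a univalent branch of $f^{-(N-1)}$
which takes $u$ to $w$. This branch omits $J$, so (\ref{koebe}) gives
\begin{equation}\label{two}
|Df^{N-1}(w)|\ge c\,r/\delta(w).
\end{equation}

On the whole sphere, $|Df(y)|$ is comparable to the product of the distances from
$y$ to the critical points, counted with multiplicity. All critical points are at
distance at least $r/2$ from $u$. Therefore $|Df|\le C|Df(u)|$ on the closed disc
of radius $r$ about $u$. This disc meets $J$, so
\begin{equation}\label{three}
\delta(w_N)\le C\,r\,|Df(u)|.
\end{equation}
By Lemma~\ref{SP}, $\tau(w)\ge|Df^{N-1}(w)|\,|Df(u)|\,\tau(w_N)$. Substituting
(\ref{one}), (\ref{two}) and (\ref{three}) completes the proof.
\end{proof}

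\subsection{The area of a neighborhood of the Julia set}

Lemma~\ref{lower} and (\ref{upper}) give
\begin{equation}\label{key}
c\,\delta(w)^{h-kh}\le\int\frac{dm(y)}{[y,w]^{kh}},\qquad w\in F .
\end{equation}
Integrate this with respect to area over $F_s=\{w:s\le\delta(w)<2s\}$.
If $y\in J$ and $w\in F_s$, then $[y,w]\ge s$. Since $kh>2$, the integral of
$[y,w]^{-kh}$ over all $w$ with $[y,w]\ge s$ is at most $Cs^{2-kh}$.
So by Fubini's theorem,
$$\area(F_s)\le Cs^{2-h}.$$
We sum over $s=r/2,r/4,\dots$ and use that $J$ has zero area
(Lemma~\ref{DW}). The result is
$$\area\{w:\delta(w)<r\}\le Cr^{2-h}.$$

Take a maximal $r$-separated subset of $J$. The discs of radius $r/2$ about its
points are disjoint and lie in $\{\delta<r\}$, so it has at most $Cr^{-h}$ points.
The discs of radius $r$ about these points cover $J$.

It follows that $J$ has finite $h$-dimensional Hausdorff measure, and that its
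upper box dimension is at most $h$. The Hausdorff dimension is at least $h$ by
the definition of $h$. The packing dimension and the lower box dimension lie
between the Hausdorff dimension and the upper box dimension. Theorem~\ref{main}
is proved.

\section{Maps which satisfy the hypothesis}

{\em Proof of Theorem \ref{second}.}
(i) In view of Lemma~\ref{DW}, it remains to show that a parabolic point $a$ has
only one attracting petal. If it had $p\ge2$ petals, then points $w,w'$ in
different petals would satisfy $[f^{n}(w),f^{n}(w')]\ge cn^{-1/p}$ for large $n$.
This contradicts (\ref{sumh}), since $h/p<1$.

(ii) The critical orbits in $F$ accumulate only at $a$, and $f^n\to a$ locally
uniformly in $F$. So there is a disc $D\subset F$ about $w$ which meets no forward
critical orbit and is disjoint from all $f^n(D)$, $n\ge1$. The components of the
sets $f^{-n}(D)$, $n\ge0$, are pairwise disjoint, and they are mapped univalently
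onto $D$. By (\ref{koebe}), the component associated with a pair $(n,y)$ contains
$B(y,c/|Df^n(y)|)$. In particular, only finitely many pairs have $|Df^n(y)|\le1$.

Let $Y$ be the set of points $y$ coming from pairs with $R/2<|Df^n(y)|\le R$.
These points are at distance at least $c/R$ from one another and from $J$. As
$kh>2$, it follows that $\sum_{y\in Y}[x,y]^{-kh}\le CR^{kh}$ for every $x\in J$.
So (\ref{upper}) gives $\sum_{y\in Y}T(y)\le CR^{kh}$. On the other hand,
Lemma~\ref{SP} gives $T(y)\ge T(w)(R/2)^{(k-1)h}$ for $y\in Y$, and $T(w)>0$ by
Lemma~\ref{base}. Hence $Y$ has at most $CR^h$ points. Summing over dyadic
ranges, we get $\nu(R)\le CR^h$.

For the lower bound, take a compact forward invariant expanding set $X\subset J$
with $\dim_HX>h-\epsilon/2$. By expansion and bounded distortion there is $r_0>0$
with the following property. For every $x\in X$ and every small $r$, some iterate
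$f^n$ maps a subdomain of $B(x,r)$ univalently onto $B(f^n(x),r_0)$, with
$|Df^n|\le C/r$. The point $w$ is not exceptional, so every disc of radius $r_0$
centered on $J$ contains a preimage of $w$ of bounded order. Thus $B(x,r)$
contains a point $y$ with $f^{n'}(y)=w$ and $|Df^{n'}(y)|\le C/r$ for some $n'$.
For small $r$, the set $X$ has a $2r$-separated subset with at least
$r^{-h+\epsilon/2}$ points. So $\nu(C/r)\ge r^{-h+\epsilon/2}$, and the lower
bound follows.

(iii) Section 1 applies to any $h$-conformal measure and to any large $k$.
Put $s=c_0r^{k/(k-1)}$, where $0<c_0<1/2$. Let $w\in F\cap B(z,s)$, so that
$\delta(w)<s<r/2$. The points $y\notin B(z,r)$ contribute at most $(2/r)^{kh}$ to
the right side of (\ref{key}). If $c_0$ is small, this is less than half of the
left side. So for these $w$, the inequality (\ref{key}) holds, with a smaller
constant, for the restriction of $m$ to $B(z,r)$. Integrating over the sets
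$F_{s/2^j}\cap B(z,s)$, $j\ge1$, as before, we obtain
$$\area B(z,s)\le C\,m(B(z,r))\,s^{2-h}.$$
Thus $m(B(z,r))\ge c\,r^{hk/(k-1)}$, and it remains to take $k$ large.
\qed

\subsection{Examples}

The first example shows that the endpoint case of Lemma~\ref{strict}, where real
multipliers enter, does occur.

\begin{example}
For real $b>1/4$, the polynomial $z^2+b$ is hyperbolic with a Cantor Julia set.
Its hyperbolic dimension is continuous in $b$ and tends to $0$ as $b\to\infty$.
It exceeds $1$ for $b=1/4$ by \cite[Theorem 2]{PZ}, and hence for $b$ close to
$1/4$ by lower semicontinuity. So $h=1$ for some $b>1/4$. The finite fixed points
have multipliers $1\pm i\sqrt{4b-1}$, which are repelling and not real, so $J$ is
not contained in a circle.
\end{example}

\begin{example}
The parabolic alternative occurs, and the Hausdorff measure in
Theorem~\ref{main} can be zero. Let $f(z)=z+1-1/z$. This map preserves the upper
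and lower half-planes, and $\infty$ is a parabolic point which attracts the ray
$(1,\infty)$. So $J\subset(-\infty,1]\cup\{\infty\}$. Since $J$ is completely
invariant, its harmonic measure in the upper half-plane is the same at $i$ as at
$f^n(i)$. But $f^n(i)\to\infty$ with $\arg f^n(i)\to0$, so this harmonic measure
is zero, and $J$ has zero length. The critical points $\pm i$ are in $F$. For
parabolic maps without critical points on $J$, Denker and Urba\'nski \cite{DU2}
proved that the $h$-dimensional Hausdorff measure of $J$ is positive exactly when
$h\ge1$. Hence $h<1$, and this measure vanishes.
\end{example}

\begin{example}
For small $b$, the polynomial $z^2+b$ has two attracting fixed points, and its
hyperbolic dimension tends to $1$ as $b\to0$. So in Theorem~\ref{second}(i) the
bound $1$ cannot be raised. The case $b=0$ shows that circles have to be excluded
when $h=1$.
\end{example}

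\end{document}
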